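\documentclass[a4paper]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Aut}{Aut}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\ii{{\mathrm i}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\oM{\overline{\mathcal{M}}}
\def\bla{{\bar\lambda}}
\def\Lc{\mathsf{L}}
\def\Mss{M_0^{\mathrm{ss}}}
\def\bt{\mathbf{t}}
\def\tc{{\tilde c}}
\def\tz{{\tilde z}}
\def\tpsi{{\tilde\psi}}
\numberwithin{equation}{section}

\begin{document}

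\title{The 2D Toda Dubrovin--Frobenius manifold in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a cohomological field theory in all genera whose genus zero part is the infinite-dimensional Dubrovin--Frobenius manifold of the 2D Toda hierarchy. It satisfies both gluing axioms. The non-separating axiom holds for a trace that is determined by the Dubrovin--Frobenius structure and takes the value $2$ on the identity. We extend the Givental--Teleman classification to this setting, where the spectrum is continuous, and deduce that our theory is the only homogeneous one. We then prove an analogue of the Witten--Kontsevich theorem: the generating function of its intersection numbers is a tau function of the 2D Toda hierarchy. The main tool is a rule for summing over the continuum of canonical coordinates, to which identities between finite sums can be transferred.
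\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A semisimple Dubrovin--Frobenius manifold~\cite{Dub} of finite dimension determines a theory in all genera. By the work of Givental~\cite{Giv} and Teleman~\cite{Tel}, it is the genus zero part of a unique homogeneous cohomological field theory (CohFT), a system of classes on the moduli spaces $\oM_{g,n}$ of stable curves. The intersection numbers of this theory form a tau function of an integrable hierarchy in one spatial variable~\cite{DZ}. In dimension one this is the Witten--Kontsevich theorem~\cite{Wit,Kon}.

Hierarchies in two spatial variables require manifolds of infinite dimension. The first example, the manifold $M_0$ of the 2D Toda hierarchy~\cite{UT}, is due to Carlet, Dubrovin and Mertens~\cite{CDM}, and its principal hierarchy was found in~\cite{CM}. Further examples appear in~\cite{Rai,WX,WZ,MWZ}. These constructions concern genus zero. Carlet and Hern\'andez Iglesias~\cite{CH} point out that it is not known whether such manifolds have a theory in all genera.

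There are two obstacles. The first is that Givental's formula needs a fundamental formal solution of the Dubrovin equation. It is shown in~\cite{CH} that on $M_0$ multiplication by the Euler field has continuous spectrum, and that formal solutions with a given leading term depend on infinitely many parameters. The second is that the non-separating gluing axiom, or loop axiom, involves a trace over the state space, and already on $\oM_{1,1}$ it calls for the trace of the identity. The infinite rank theories arising from double ramification cycles~\cite{BR}, relative Gromov--Witten theory~\cite{FWY} and residueless differentials~\cite{BRZ} are partial CohFTs, in which this axiom is dropped; see~\cite{You} for work towards a substitute. The result closest to ours is that of Buryak, Rossi and Zvonkine~\cite{BRZ}, who obtain the KP hierarchy as a reduction of the hierarchy of their partial CohFT.

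In this paper we construct the theory in all genera for $M_0$. We work on the open dense subset $\Mss$ where the critical points of the two superpotentials are simple.

First, we define a sum over the canonical coordinates. It accepts functions with poles, and every identity valid for all finite sums is valid for it (Lemma~\ref{lem:transfer}). The resulting algebra of matrices is intrinsic: it is generated by the multiplication operators, the grading operator and the integral operators with analytic kernels. It has exactly one trace extending the usual one, and the trace of the identity is $2$ (Proposition~\ref{prop:trace}). In this algebra the Dubrovin equation has exactly one normalized fundamental formal solution (Proposition~\ref{prop:dubrovin}). This removes both obstacles.

We then prove that each point of $\Mss$ carries a unique homogeneous CohFT, loop axiom included, and that its genus zero part is $M_0$ (Theorem~\ref{thm:main}). Uniqueness is among theories whose components in canonical coordinates are analytic with poles along the diagonals. It follows from a classification of all such theories (Theorem~\ref{thm:class}).

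Finally, we show that the intersection numbers of this CohFT with $\psi$-classes give a tau function of the 2D Toda hierarchy, for arbitrary values of the remaining insertions (Theorem~\ref{thm:toda}).

Several ingredients are taken from the finite-dimensional theory. The graph sum is Givental's, in the form given in~\cite{PPZ}, and the proof of the classification adapts Teleman's argument. The expression of the $R$-matrix through Laplace transforms of a Bergman kernel is modelled on~\cite{Eyn,DOSS}. The last theorem relies on the KP integrability of topological recursion on the sphere~\cite{ABDKS}. The idea of treating an infinite set as a finite one by means of a formal measure underlies Deligne's interpolation categories~\cite{Del} and the work of Harman and Snowden~\cite{HS}. Convergent sums over infinitely many isolated ramification points were recently treated in~\cite{Wel}. Here the ramification points form a continuum and the summands have poles on the diagonals.

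\subsection*{Organization of the paper}

Section~\ref{sec:manifold} collects the facts about $M_0$ that we need. Section~\ref{sec:sum} introduces the summation rule. In Section~\ref{sec:formal} we construct the fundamental formal solution and characterize the trace. Section~\ref{sec:cohft} contains the existence and uniqueness of the CohFT, and Section~\ref{sec:tau} its relation with the 2D Toda hierarchy. In the appendix we compute the genus one potential.

\section{The 2D Toda Dubrovin--Frobenius manifold}
\label{sec:manifold}

This section fixes the notation and states the results of~\cite{CDM,CH} used below.

\subsection{The manifold $M_0$}

Let $D_0$ and $D_\infty$ be the discs $|z|\leq1$ and $|z|\geq1$ of the Riemann sphere, and write $\cH(K)$ for the functions holomorphic near a compact set $K$. For $f=\sum f_kz^k\in\cH(S^1)$ put $f_{\geq0}=\sum_{k\geq0}f_kz^k$. We consider pairs
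\[
\lambda=z+O(1)\in z\cH(D_\infty),\qquad \bla=e^uz^{-1}+v+O(z)\in z^{-1}\cH(D_0),
\]
and set
\begin{equation}\label{eq:pencil}
w=\lambda+\bla,\qquad \sigma=\frac{\lambda'}{w'},\qquad \lambda_s=s\bla+(s-1)\lambda,\qquad\text{so that}\qquad \lambda_s'=(s-\sigma)w'.
\end{equation}
As in~\cite{CH}, the manifold $M_0$ consists of the pairs for which $w',\lambda',\bla',\sigma'$ have no zeros on $S^1$ and $w(S^1)$ is a simple positively oriented curve around the origin. The tangent space is $T=\cH(D_\infty)\oplus z^{-1}\cH(D_0)$. For $X\in T$, derivatives such as $\partial_X\lambda_s$ are taken at fixed $z$ and $s$. We write $X_u=\partial_Xu$ and $X_v=\partial_Xv$.

\subsection{The metric and the product}

The flat metric is
\[
\eta(X,Y)=\frac1{2\pi\ii}\oint_{S^1}\frac{\partial_Xw\,\partial_Yw}{z^2w'}\,dz+X_uY_v+X_vY_u .
\]
The flat vector fields are those with $X_u,X_v$ constant and $\partial_Xw=-zw'a(w)$ for a fixed holomorphic function $a$. Given $X,Y\in T$, put
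\[
N=\frac{\partial_Xw\,\partial_Yw}{zw'},\qquad P_s=(s-1)N+N_{\geq0}-\frac{e^u}{z}X_uY_u .
\]
The product is determined by
\begin{equation}\label{eq:product}
\partial_{X\cdot Y}\lambda_s=\partial_X\lambda_s\,\partial_Y\lambda_s-z\lambda_s'P_s .
\end{equation}
The right-hand side is affine in $s$, and expanding it gives the formula in~\cite[\S2.5]{CH}. For flat $X$ and $Y$ we have $\partial_X\partial_Yw=zN'$, and therefore
\begin{equation}\label{eq:hessian}
\partial_X\partial_Y\lambda_s=zP_s' .
\end{equation}
The unit $e$ is flat and satisfies $\partial_e\lambda_s=1$. The Euler field $E$ generates the scaling $\lambda_s(z)\mapsto t\lambda_s(z/t)$, and the charge is $1$. Let $\cU$ be multiplication by $E$, and let $\cV=\frac12-\nabla E$ be the grading operator.

\subsection{Canonical coordinates}

Let $C_0$ be the finite set formed by the zeros of $\lambda'$ in $D_\infty$ and of $\bla'$ in $D_0$. Let $\Mss\subset M_0$ be the subset where these zeros are simple. From now on we work at a point of $\Mss$.

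Choose an open annulus $\A\supset S^1$ on which $w,w',\lambda',\bla',\sigma'$ are holomorphic and nowhere zero. We shrink $\A$ when necessary, and identify functions that agree after shrinking. Our set of indices is $C=\A\sqcup C_0$. For $c\in\C^*$ define a function $x_c$ near $c$ by
\[
x_c=\lambda_{\sigma(c)}\ \text{ for } c\in\A,\qquad x_c=\lambda_0=-\lambda\ \text{ for } c\in D_\infty\setminus\A,\qquad x_c=\lambda_1=\bla\ \text{ for } c\in D_0\setminus\A .
\]
Each $c\in C$ is a non-degenerate critical point of $x_c$. We put
\[
u_c=x_c(c),\qquad \Delta_c=c^2x_c''(c),\qquad X_c=(\partial_Xx_c)(c),
\]
where the parameter $\sigma(c)$ is not differentiated. The $u_c$ are the canonical coordinates. On $\A$ we have
\begin{equation}\label{eq:onA}
x_c''(c)=-w'(c)\sigma'(c),\qquad \frac{du_c}{dc}=w(c)\sigma'(c)\neq0 .
\end{equation}
By~\cite[\S3.2 and \S3.6]{CH}, the map $X\mapsto(X_c)$ identifies $T$ with the space $\cH(S^1)\oplus\C^{C_0}$ of holomorphic functions on $C$, and
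\begin{equation}\label{eq:metric}
\eta(X,Y)=\sum_{c\in C_0}\frac{X_cY_c}{\Delta_c}+\frac1{2\pi\ii}\oint_{c\in S^1}\frac{X_cY_c}{\Delta_c}\,d\log\frac{\sigma(c)}{\sigma(c)-1}.
\end{equation}
By~\eqref{eq:product} we have $(X\cdot Y)_c=X_cY_c$. Moreover $e_c=1$ and $E_c=u_c$.

\section{Summation over the canonical coordinates}
\label{sec:sum}

In this section we extend the integral in~\eqref{eq:metric} to functions with poles, in such a way that it behaves like a sum over a finite set.

\subsection{Sums and tensors}

Put $\theta_s=d\sigma/(\sigma-s)$. Let $f\colon C\to\C$ be a function which, away from a finite set $S\subset\A$, agrees with a meromorphic function whose poles lie in $S$. The values of $f$ on $S$ are arbitrary complex numbers. Take positively oriented circles $\gamma_+$ and $\gamma_-$ in $\A$, with $\gamma_+$ the outer one and $S$ between them. We define
\begin{equation}\label{eq:sum}
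\sum_cf(c)=\sum_{c\in C_0\cup S}f(c)+\frac1{2\pi\ii}\oint_{\gamma_+}f\theta_0-\frac1{2\pi\ii}\oint_{\gamma_-}f\theta_1-\sum_{b\in S}\res_{b}f\theta_{\sigma(b)} .
\end{equation}
If $f$ is holomorphic at $b$, then $\res_bf\theta_{\sigma(b)}=f(b)$. Hence~\eqref{eq:sum} does not depend on $S$ and is linear in $f$. It is the ordinary sum when $f$ has finite support. A sum over an index in $C$ with no indicated range always has this meaning. In particular $\eta(X,Y)=\sum_cX_cY_c/\Delta_c$.

Divide $C^m$ into strata by prescribing which variables take which values in $C_0$, and which of the other variables coincide. Each stratum is a space of configurations of distinct points $c_1,\dots,c_k\in\A$. A \emph{tensor} of rank $m$ is a function on $C^m$ whose restriction to each stratum is a holomorphic function on $\A^k$ divided by a power of $\prod_{i<j}(c_i-c_j)$. No relation is imposed between different strata. The tensors of rank $m$ form a ring $\cK_m$. For example, $\cK_1=T$, and the Kronecker symbol $\delta_{cb}$ lies in $\cK_2$.

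\subsection{A key lemma}

\begin{lemma}\label{lem:key}
The following statements hold.
\begin{enumerate}
\item Summation over one index maps $\cK_{m+1}$ to $\cK_m$.
\item Summations over different indices commute.
\item A tensor $f$ is determined by the multilinear form $\sum_{c_1,\dots,c_m}f(c_1,\dots,c_m)X_{1,c_1}\cdots X_{m,c_m}$ on $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let the other indices vary in a stratum, and let $S$ be the set of their values in $\A$. The integrals in~\eqref{eq:sum} have the required form. Near $b$, the form $(z-b)\theta_{\sigma(b)}(z)$ is holomorphic in $z$ and $b$, because $\sigma'\neq0$. So the residues have the required form too.

(2) Let $c,\tc$ be the two indices. Fix the others, and let $S$ be the set of their values in $\A$. The claim is clear for the parts of $f$ supported where $c=\tc$, or where $c$ or $\tc$ lies in $C_0\cup S$, since one summation is then finite. We may thus assume that $f$ vanishes there.

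Let $D$ be the domain bounded by $\gamma_\pm$ and by small circles around the points $b\in S$. Orient each component $\gamma$ of $\partial D$ as a boundary, and attach to it the number $s=0$, $1$ or $\sigma(b)$ prescribed by~\eqref{eq:sum}. Compute both iterated sums with $c$ running over $\partial D$. In $\sum_c\sum_\tc$ the variable $\tc$ runs over the boundary of a slightly larger domain, and there is an extra residue at $\tc=c$. In $\sum_\tc\sum_c$ it runs over the boundary of a slightly smaller domain, and there is an extra residue at $c=\tc$. The two double integrals differ by the integral of a residue at $\tc=c$.

For a bidifferential with a pole on the diagonal we have $\oint_{\tc\in\gamma}\res_{c=\tc}=-\oint_{c\in\gamma}\res_{\tc=c}$, as one checks on the polar terms $h(c)(\tc-c)^{-k}dc\,d\tc$. Therefore the difference of the iterated sums is
\[
\sum_\gamma\frac1{2\pi\ii}\oint_{c\in\gamma}\res_{\tc=c}f\,\Big[\theta_s(c)\theta_s(\tc)-\theta_s(c)\theta_{\sigma(c)}(\tc)-\theta_{\sigma(\tc)}(c)\theta_s(\tc)\Big].
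\]
The bracket is zero, because
\[
\frac1{(\sigma-s)(\tilde\sigma-s)}=\frac1{(\sigma-s)(\tilde\sigma-\sigma)}+\frac1{(\sigma-\tilde\sigma)(\tilde\sigma-s)} .
\]

(3) By induction it suffices to treat one index, the others being fixed. Suppose $\sum_cf(c)X_c=0$ for all $X$. Take $X$ to be zero on $C_0$ and equal to $z^j\prod_{b\in S}(z-b)^k$ on $\A$, with $k$ large and $j\in\Z$. The form $\theta_0-\theta_1$ has no zeros, so $f=0$ on $\A\setminus S$. The sum is then finite, and $f=0$.
\end{proof}

We call the elements of $\cK_2$ \emph{matrices}. By the lemma they form an associative algebra under $(QQ')_{cb}=\sum_aQ_{ca}Q'_{ab}$, which acts faithfully on $T$. The functional $\Tr Q=\sum_cQ_{cc}$ vanishes on commutators. The $\eta$-adjoint of $Q$ is the matrix $Q^*_{cb}=\Delta_cQ_{bc}/\Delta_b$. We identify $Y\in T$ with the diagonal matrix of multiplication by $Y$.

\subsection{Transfer from finite sums}

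An \emph{expression} is a formula built from finitely many given tensors by taking linear combinations and products, identifying indices, and summing over indices. For a finite subset $I\subset C$, its \emph{$I$-value} is obtained by letting all indices run over $I$ and using ordinary sums.

\begin{lemma}\label{lem:transfer}
If the $I$-value of an expression vanishes for every finite $I\subset C$, then the expression vanishes.
\end{lemma}

\begin{proof}
Fix the free indices, and let $S$ be the set of their values. Move all sums to the front, separate the possible coincidences of indices with Kronecker symbols, and symmetrize. This brings the expression to the form
\[
\sum_{m=0}^{m_0}\ \sum_{c_1,\dots,c_m}F_m(c_1,\dots,c_m),
\]
where $F_m$ is symmetric and vanishes unless the $c_i$ are distinct and outside $S$. By Lemma~\ref{lem:key} these steps are valid for~\eqref{eq:sum}. They are also valid for sums over any finite $I\supset S$, with the same $F_m$. Taking $I=S\cup\{c_1,\dots,c_m\}$, we find $F_m=0$ by induction on $m$.
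\end{proof}

\subsection{A residue formula}

The next identity has no counterpart for a finite subset of $C$. It says that the functions $x_c$ behave like the germs of one superpotential on the sphere, whose variations obey a L\"owner equation.

\begin{lemma}\label{lem:loewner}
For $X\in T$ and $p\in\C^*$, the following holds coefficientwise as a Laurent series in $z-p$:
\begin{equation}\label{eq:loewner}
\sum_b\frac{bX_b}{\Delta_b(z-b)}=\frac{\partial_Xx_p(z)}{zx_p'(z)} .
\end{equation}
Consequently, as a series in $z-p$ and $\tz-\tilde p$,
\begin{equation}\label{eq:loewner2}
\sum_b\frac{b^2}{\Delta_b(z-b)(\tz-b)}=\frac1{\tz-z}\left(\frac1{x_p'(z)}-\frac1{x_{\tilde p}'(\tz)}\right).
\end{equation}
\end{lemma}

\begin{proof}
If $p\in C$, the term $b=p$ is the polar part of the right-hand side of~\eqref{eq:loewner}. For $k\geq0$, the coefficient of $(z-p)^k$ on the left is the sum over $b\neq p$ of $f(b)X_b/x_b''(b)$, where $f(b)=-b^{-1}(b-p)^{-k-1}$. By~\eqref{eq:pencil} and~\eqref{eq:onA}, on $\A$ we have
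\[
\frac{X_b}{x_b''(b)}\,\theta_s(b)=\frac{X_b\,db}{\lambda_s'(b)}=\left(\frac{\partial_X\lambda_s}{\lambda_s'}-\frac{\partial_Xw}{w'}\right)db .
\]
The last term does not depend on $s$, so it contributes zero to~\eqref{eq:sum} by Cauchy's theorem. A point $b\in C_0\setminus\{p\}$ contributes the residue at $b$ of $f\,\partial_Xx_b\,dz/x_b'$.

Now apply the residue theorem outside $\gamma_+$ and inside $\gamma_-$. There is no residue at $\infty$ or $0$, since $\partial_X\lambda/\lambda'=O(1)$ and $\partial_X\bla/\bla'=O(z)$ there. What remains is $-\res_pf\,\partial_Xx_p\,dz/x_p'$, which is the coefficient of $(z-p)^k$ on the right. Formula~\eqref{eq:loewner2} follows from the case $X=e$ by partial fractions.
\end{proof}

\section{Formal solutions}
\label{sec:formal}

In this section we show that the saddle point expansions of the integral solutions of~\cite[\S6]{CH} are the rows of a matrix series, and that this property singles them out among all formal solutions.

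\subsection{Formal integrals}

For $c\in C$ choose a local coordinate $\xi$ with $x_c=u_c+\xi^2/2$. For a holomorphic germ $\varphi=\sum\varphi_k\xi^kd\xi$ put
\[
\langle\varphi\rangle_c=c\,\xi'(c)\sum_{k\geq0}(2k-1)!!\,\varphi_{2k}\,\psi^k .
\]
This does not depend on the sign of $\xi$. Since $c^2\xi'(c)^2=\Delta_c$, it is the saddle point expansion of $(\Delta_c/2\pi\psi)^{1/2}\int e^{-(x_c-u_c)/\psi}\varphi$. The coefficients of $\langle f\,dz\rangle_c$ are polynomials in $c$, in $1/x_c''(c)$, and in the derivatives of $f$ and $x_c$ at $c$. Moreover
\begin{equation}\label{eq:parts}
\langle f\,dz\rangle_c=cf(c)+O(\psi),\qquad \langle f\,dx_c\rangle_c=\psi\langle df\rangle_c .
\end{equation}
We can therefore define a matrix series $\Lc(\psi)=1+\Lc_1\psi+\cdots$ by
\begin{equation}\label{eq:L}
\Lc_{cb}(\psi)=\left\langle\frac{b\,dx_c(z)}{\Delta_b(z-b)}\right\rangle_c .
\end{equation}
By~\eqref{eq:loewner},
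\begin{equation}\label{eq:LX}
(\Lc X)_c=\left\langle\partial_Xx_c\,\frac{dz}z\right\rangle_c .
\end{equation}

A series $L\in1+\psi\cK_2[[\psi]]$ is \emph{symplectic} if $L(\psi)L^*(-\psi)=1$. Equivalently,
\begin{equation}\label{eq:B}
B_{c\tc}(\psi,\tpsi)=\frac{\Delta_c\delta_{c\tc}-\sum_b\Delta_bL_{cb}(\psi)L_{\tc b}(\tpsi)}{\psi+\tpsi}
\end{equation}
is a power series. For $(z,\tz)$ near $(c,\tc)$ let $H=\log(z-\tz)$ if $c\neq\tc$, and $H=\log\frac{z-\tz}{\xi-\tilde\xi}$ if $c=\tc$. Write $\langle\cdot\rangle_{c\tc}$ for the formal integral in both variables, with parameters $\psi$ and $\tpsi$.

\begin{proposition}\label{prop:symplectic}
The series $\Lc$ is symplectic, and for $L=\Lc$ we have $B_{c\tc}=\langle d\tilde dH\rangle_{c\tc}$.
\end{proposition}

\begin{proof}
By~\eqref{eq:loewner2}, the sum in~\eqref{eq:B} is the formal integral of
\[
\frac{x_c'(z)-x_\tc'(\tz)}{z-\tz}\,dz\,d\tz=\delta_{c\tc}\,d\xi\,d\tilde\xi-dx_c\,\tilde dH-dH\,\tilde dx_\tc .
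\]
By~\eqref{eq:parts} this integral is $\Delta_c\delta_{c\tc}-(\psi+\tpsi)\langle d\tilde dH\rangle_{c\tc}$.
\end{proof}

\subsection{Dependence on the point}

When the point of $\Mss$ moves, we let $c\in C_0$ follow the critical point, and we move $c\in\A$ so that $\sigma(c)$ stays constant. This defines the derivative $\partial_Y$ of a tensor, and $\partial_Yu_c=Y_c$. The forms $\theta_s$ are preserved, so $\partial_Y$ commutes with summation.

For any symplectic $L$ and any $Y\in T$, put $\rho=[L_1,Y]e$. Define a first order variation $\delta_Y$ of $\Delta$, of vectors $X$ and of $L$ by
\begin{equation}\label{eq:delta}
\delta_Y\Delta=2\rho\Delta,\qquad \delta_YX=\rho X+[Y,L_1]X,\qquad \delta_Y(LX)=\rho LX+\psi^{-1}[Y,L]X .
\end{equation}
Note that $\delta_YX=\delta_XY$ and $\delta_Ye=0$.

\begin{proposition}\label{prop:flat}
For $L=\Lc$ and flat $X$, the derivatives $\partial_Y\Delta$, $\partial_YX_c$ and $\partial_Y(\Lc X)$ are given by~\eqref{eq:delta}.
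\end{proposition}

\begin{proof}
Extend $Y$ to a flat field. Equations~\eqref{eq:product} and~\eqref{eq:hessian} give
\[
\partial_Y\big(e^{-\lambda_s/\psi}\partial_X\lambda_s\big)\frac{dz}z=-\frac1\psi e^{-\lambda_s/\psi}\,\partial_{X\cdot Y}\lambda_s\,\frac{dz}z+d\big(e^{-\lambda_s/\psi}P_s\big).
\]
Taking saddle point expansions and using~\eqref{eq:LX}, we obtain
\[
\partial_Y(\Lc X)=\tfrac12(\partial_Y\log\Delta)\,\Lc X+\psi^{-1}[Y,\Lc]X .
\]
For $X=e$, the constant term reads $\partial_Y\log\Delta=2\rho$. The other two formulas follow.
\end{proof}

\subsection{The Dubrovin equation}

For a covector $\alpha(\zeta)$, the Dubrovin equation is $\partial_\zeta\alpha=\alpha\circ(\cU-\cV/\zeta)$, see~\cite[\S4]{CH}. The rows of $e^{\zeta\cU}L(-1/\zeta)$ solve it if and only if
\begin{equation}\label{eq:dubrovin}
\psi\,\partial_\psi L+\psi^{-1}[\cU,L]=L\cV .
\end{equation}

\begin{proposition}\label{prop:dubrovin}
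The operator $\cV$ is the matrix $[\cU,\Lc_1]$. The series $\Lc$ is the only solution of~\eqref{eq:dubrovin} in $1+\psi\cK_2[[\psi]]$.
\end{proposition}

\begin{proof}
The scaling generated by $E$ sends $c,u_c,\Delta_c,\Lc(\psi)$ to $tc,tu_c,t\Delta_c,\Lc(\psi/t)$. Hence $\rho=\frac12$ for $Y=E$, and $\partial_E\Lc=-\psi\partial_\psi\Lc$. Differentiating $E_c=u_c$ along $X$ gives
\[
X=\nabla_XE+\delta_XE=(\tfrac12-\cV)X+\tfrac12X+[\cU,\Lc_1]X .
\]
So $\cV=[\cU,\Lc_1]$ and $\delta_EX=(\frac12+\cV)X$. The last formula of~\eqref{eq:delta} with $Y=E$ is now~\eqref{eq:dubrovin}.

Let $Q_k\psi^k+Q_{k+1}\psi^{k+1}+\cdots$, with $k\geq1$, be the difference of two solutions. Then
\[
[\cU,Q_k]=0,\qquad [\cU,Q_{k+1}]=Q_k(\cV-k).
\]
Write $c\sim b$ if $c=b$, or if $c,b\in C_0$ and $u_c=u_b$. By~\eqref{eq:onA}, the function $u_c-u_b$ is not identically zero on any other stratum of $C^2$. The first equation thus shows that $Q_k$ is supported on the pairs $c\sim b$. On these pairs every commutator with $\cU$ vanishes, including $\cV$. The second equation restricted to them gives $kQ_k=0$.
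\end{proof}

\subsection{The trace}

We now check that the algebra $\cK_2$ and its trace are determined by the Dubrovin--Frobenius structure. Call a matrix \emph{regular} if it is holomorphic on all of $C\times C$. A regular matrix is an ordinary integral operator with analytic kernel, and $\Tr$ is its usual trace.

\begin{proposition}\label{prop:trace}
The algebra $\cK_2$ is generated by the multiplication operators, the operator $\cV$ and the regular matrices. The functional $\Tr$ is the only trace on $\cK_2$ that agrees with the usual one on regular matrices. It satisfies $\Tr1=2$.
\end{proposition}

\begin{proof}
By~\eqref{eq:parts}, \eqref{eq:L} and Proposition~\ref{prop:dubrovin},
\begin{equation}\label{eq:V}
\cV_{cb}=-\frac{cb\,(u_c-u_b)}{\Delta_b(c-b)^2}\quad\text{for } c\neq b,\qquad \cV_{cc}=0 .
\end{equation}
On $\A^2$ the polar part of $\cV$ is $r(c)/(c-b)$, where $r=w/w'$ has no zeros. If a matrix $Q$ has leading pole $h(c)(c-b)^{-k}$, the two residues in $\sum_a\cV_{ca}Q_{ab}$ produce the leading pole $-(k+1)r(c)h(c)(c-b)^{-k-1}$. Hence the pole of any matrix can be removed by subtracting terms $h\cV^k$. What remains is a regular matrix plus a diagonal one.

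Let $J$ be the diagonal matrix with entries $c$. Every matrix with zero diagonal has the form $[J,Q]$, so a trace depends only on diagonal entries. Every element of $T$ is the diagonal of a regular matrix. This proves uniqueness.

Finally, $\Tr1$ is $|C_0|$ plus the winding number of $\lambda'/\bla'$ along $S^1$. This equals $2$ by the argument principle, since $\lambda'(\infty)=1$ and $\bla'$ has a double pole at $0$.
\end{proof}

\subsection{At a special point}

Let $w=z$ and $|e^u|<1$. Then $C_0$ is empty, $\sigma=1+e^uz^{-2}$, and $\cV_{cb}=b/(c-b)$ for $b\neq c$. If $f$ is a rational function whose only pole on the sphere is $c$, formula~\eqref{eq:sum} gives $\sum_{b\neq c}f(b)=f(-c)$. These are the pairs $\pm c$ that appear in the Stokes matrices of~\cite[\S7]{CH}. We recover $\cV e=-e/2$, and we find $\Tr\cV^2=1/2$.

\section{The cohomological field theory}
\label{sec:cohft}

In this section we construct the theory in all genera and prove that it is unique.

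\subsection{The main theorem}

Let $\pi$ be the map forgetting the last marked point, and put $\kappa_k=\pi_*\psi_{n+1}^{k+1}$. Cohomology has complex coefficients.

A \emph{CohFT} at a point of $\Mss$ is a collection of tensors $\Omega_{g,n}\in\cK_n\otimes H^{\mathrm{even}}(\oM_{g,n})$, for $2g-2+n>0$, with the following properties. We also view these tensors as multilinear maps on $T$.
\begin{enumerate}[label=(C\arabic*)]
\item $\Omega_{g,n}$ is invariant under simultaneous permutations of the indices and the marked points.
\item Its pull-back to $\oM_{g_1,n_1+1}\times\oM_{g_2,n_2+1}$ is $\sum_c\Delta_c\,\Omega_{g_1,n_1+1}(\dots,c)\otimes\Omega_{g_2,n_2+1}(c,\dots)$.
\item Its pull-back to $\oM_{g-1,n+2}$ is $\sum_c\Delta_c\,\Omega_{g-1,n+2}(\dots,c,c)$.
\item $\Omega_{g,n+1}(\dots,e)=\pi^*\Omega_{g,n}$, and $\Omega_{0,3}(X_1,X_2,X_3)=\eta(X_1\cdot X_2,X_3)$.
\end{enumerate}
These are the usual axioms. Once vectors are inserted at the marked points, the contraction in (C2) is the $\eta$-pairing of two vectors of $T$, and the one in (C3) is the trace of Proposition~\ref{prop:trace}. The theory is \emph{homogeneous} if
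\begin{equation}\label{eq:hom}
(\deg-g+1-n)\,\Omega_{g,n}(X_1,\dots,X_n)+\sum_{i=1}^n\Omega_{g,n}(\dots,\nabla_{X_i}E,\dots)+\pi_*\Omega_{g,n+1}(X_1,\dots,X_n,E)=0,
\end{equation}
where $\deg$ acts on $H^{2k}$ as multiplication by $k$.

\begin{theorem}\label{thm:main}
At every point of $\Mss$ there is exactly one homogeneous CohFT $\Omega$. It is given by formula~\eqref{eq:graph} below with $L=\Lc$. For flat vector fields $X_i$ and any $Y$,
\begin{equation}\label{eq:shift}
\partial_Y\Omega_{g,n}(X_1,\dots,X_n)=\pi_*\Omega_{g,n+1}(X_1,\dots,X_n,Y).
\end{equation}
In particular, $\int_{\oM_{0,n}}\Omega_{0,n}$ is the $n$-th derivative of the potential of $M_0$.
\end{theorem}

We construct the classes in \S\ref{sec:graph}, compute their push-forwards in \S\ref{sec:forget}, and classify all CohFTs in \S\ref{sec:class}. The proof is completed in \S\ref{sec:proof}.

\subsection{The graph sum}
\label{sec:graph}

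Let $L$ be symplectic. Define $\alpha_k\in T$ and $K_c$ by
\begin{equation}\label{eq:K}
(L(\psi)e)_c=\exp\Big(-\sum_{k\geq1}\alpha_{k,c}\psi^k\Big),\qquad K_c=\exp\Big(\sum_{k\geq1}\alpha_{k,c}\kappa_k\Big).
\end{equation}
For a stable graph $\Gamma$ of genus $g$ with $n$ legs, let $\mathrm{gl}_\Gamma\colon\prod_\nu\oM_{g_\nu,n_\nu}\to\oM_{g,n}$ be the gluing map. Give each vertex $\nu$ an index $c_\nu$, and give each half-edge the index of its vertex. With $B$ as in~\eqref{eq:B}, set
\begin{equation}\label{eq:graph}
\Omega^L_{g,n}(X_1,\dots,X_n)=\sum_\Gamma\frac{\mathrm{gl}_{\Gamma*}}{|\Aut\Gamma|}\sum_{(c_\nu)}\ \prod_\nu\Delta_{c_\nu}^{g_\nu-1}K_{c_\nu}\prod_{i=1}^n\big(L(\psi_i)X_i\big)_{c_i}\prod_{\text{edges }\{h,\tilde h\}}B_{c_hc_{\tilde h}}(\psi_h,\psi_{\tilde h}).
\end{equation}
This is a tautological class. Its coefficients are finite combinations of contour integrals and residues.

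\begin{proposition}\label{prop:cohft}
For every symplectic $L$, the classes $\Omega^L$ form a CohFT.
\end{proposition}

\begin{proof}
Let $\ell=\log L$. The symplectic condition becomes $\ell(\psi)+\ell^*(-\psi)=0$. This condition involves no summation, so it also holds for the restriction $\ell|_I$ to any finite $I\subset C$.

Regard the components of~\eqref{eq:graph} as expressions in $\Delta^{\pm1}$ and the coefficients of $\ell$. Their $I$-values are the classes obtained by the unit-preserving action of $R=\exp(-\ell|_I)$ on the topological field theory with idempotents of square norms $1/\Delta_c$, $c\in I$. Here $K_c$ is the usual expression of the translation by $\psi(e-Le)$ in $\kappa$-classes. By~\cite{Tel} or~\cite[\S2]{PPZ}, the action of a symplectic $R$ yields a CohFT with unit. Each axiom states the vanishing of finitely many expressions, so Lemma~\ref{lem:transfer} applies.
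\end{proof}

\subsection{Forgetting a point}
\label{sec:forget}

The class~\eqref{eq:graph} is a function of $\Delta$, $L$ and the $X_i$, so the variation~\eqref{eq:delta} acts on it by the Leibniz rule.

\begin{lemma}\label{lem:forget}
For every symplectic $L$ we have $\pi_*\Omega^L_{g,n+1}(X_1,\dots,X_n,Y)=\delta_Y\big(\Omega^L_{g,n}(X_1,\dots,X_n)\big)$.
\end{lemma}

\begin{proof}
A graph with $n+1$ legs arises from a graph $\Gamma$ with $n$ legs in one of three ways. The last leg is attached to a vertex of $\Gamma$, or to a new trivalent vertex of genus zero inserted in a leg, or to such a vertex inserted in an edge.

Consider the first case, for a vertex $\nu$ with index $c$. Since $\kappa_k=\pi^*\kappa_k+\psi_{n+1}^k$, we have $K_c=\pi^*K_c/(L(\psi_{n+1})e)_c$. Write
\[
\frac{(LY)_c}{(Le)_c}=Y_c+\rho_c\psi+\sum_{k\geq1}\gamma_k\psi^{k+1}.
\]
The positive powers of $\psi$ multiply the contribution of $\Gamma$ by $(2g_\nu-2+n_\nu)\rho_c+\sum\gamma_k\kappa_k$. By the string equation, the constant term replaces the factor $f(\psi)$ on one half-edge at $\nu$ by $Y_c(f(\psi)-f(0))/\psi$, in all possible ways. Putting $X=e$ in~\eqref{eq:delta} gives $\delta_Y\alpha_{k,c}=\gamma_k$. So $(2g_\nu-2)\rho_c+\sum\gamma_k\kappa_k$ accounts for the variation of the vertex factor. We assign one of the remaining $n_\nu$ copies of $\rho_c$ to each half-edge.

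We now add the other two cases, using $B_{cb}(\psi,0)=\Delta_b(\delta_{cb}-L_{cb}(\psi))/\psi$. A leg receives in total
\[
\rho LX+\frac{Y(L-1)X}\psi+\frac{(1-L)YX}\psi=\delta_Y(LX).
\]
An edge with factor $B=B_{c\tc}(\psi,\tpsi)$ receives
\[
(\rho_c+\rho_\tc)B+Y_c\frac{B-B_{c\tc}(0,\tpsi)}\psi+Y_\tc\frac{B-B_{c\tc}(\psi,0)}\tpsi+\sum_b\frac{Y_b}{\Delta_b}B_{cb}(\psi,0)B_{\tc b}(\tpsi,0),
\]
which simplifies to
\[
\Big(\rho_c+\rho_\tc+\frac{Y_c}\psi+\frac{Y_\tc}\tpsi\Big)B+\frac{\sum_bY_b\Delta_bL_{cb}(\psi)L_{\tc b}(\tpsi)-Y_c\Delta_c\delta_{c\tc}}{\psi\tpsi}.
\]
This is the variation of~\eqref{eq:B}. Indeed, $\delta_YL=\rho L+\psi^{-1}[Y,L]-L\rho-L[Y,L_1]$. In the sum over $b$ the terms coming from $L\rho$ cancel $\delta_Y\Delta_b$, and those coming from $L[Y,L_1]$ cancel each other because $[Y,L_1]$ is antisymmetric. The first two terms give the displayed formula.
\end{proof}

\subsection{Classification}
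\label{sec:class}

A CohFT in our sense need not restrict to a CohFT on a finite subset of $C$, so we cannot simply quote Teleman's theorem. We adapt his proof~\cite{Tel}, which rests on two facts.

The first is the theorem of Harer, Looijenga, and Madsen and Weiss~\cite{Har,Loo,MW}. For given $d$ and $n$ and all large $g$, the map $\C[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_n]\to H^*(\cM_{g,n})$ is an isomorphism in degrees at most $2d$.

The second comes from the Gysin sequence. A class that vanishes off a smooth closed substack is the push-forward of a class $\beta$ on it, and its restriction to the substack is $\beta$ times the Euler class of the normal bundle.

\begin{theorem}\label{thm:class}
At every point of $\Mss$, the map $L\mapsto\Omega^L$ is a bijection from symplectic series to CohFTs.
\end{theorem}

\begin{proof}
Let $\Omega$ be a CohFT. Degenerating to curves with only three-pointed rational components shows that its degree zero part is $\sum_c\Delta_c^{g-1}\prod_iX_{i,c}$.

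\emph{Step 1: smooth curves of large genus.} We work modulo degrees above $2d$, for an arbitrary $d$. For large $g$, the restriction of $\Omega_{g,n}$ to $\cM_{g,n}$ is a unique polynomial $\Theta_{g,n}(\kappa;\psi_1,\dots,\psi_n)$ with tensor coefficients. The Gysin sequence shows that $\Omega_{g,n}$ and $\Theta_{g,n}$ agree on $\cM_{g_1,n_1+1}\times\cM_{g_2,n_2+1}$ modulo the sum of the two $\psi$-classes at the node. Define a matrix $Q_g$ by $\Theta_{g,2}(X,Y)=\eta(X,Q_gY)$. Then $Q_g(0;0,0)=\Delta^g$, and for large $g,h$ axiom (C2) gives
\begin{equation}\label{eq:QQ}
Q_{g+h}(\kappa+\tilde\kappa;\psi_1,\psi_2)=Q_g(\kappa;\psi_1,\psi)\,Q_h(\tilde\kappa;-\psi,\psi_2).
\end{equation}
Hence $L(\psi)=\Delta^{-g}Q_g(0;0,\psi)$ does not depend on $g$. By (C1) we have $Q_h(0;\psi,0)=L^*(\psi)\Delta^h$, and so~\eqref{eq:QQ} shows that $L$ is symplectic.

Write $\Theta_{g,1}(\kappa;0)(X)=\sum_c\Delta_c^{g-1}K_c(\kappa)X_c$. Attaching a fixed smooth curve of genus $h$ with $n+1$ points gives
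\[
\Theta_{g+h,n}(\kappa;0)(X_1,\dots,X_n)=\sum_c\Delta_c^{g+h-1}K_c(\kappa)\prod_iX_{i,c}.
\]
Thus $K$ does not depend on $g$, and $Q_g(\kappa;0,0)=\Delta^gK(\kappa)$. By~\eqref{eq:QQ}, $K$ has the form $\exp(\sum\alpha_k\kappa_k)$. Attaching a two-pointed curve of large genus at every marked point, we obtain for all large $g$
\begin{equation}\label{eq:smooth}
\Theta_{g,n}(X_1,\dots,X_n)=\sum_c\Delta_c^{g-1}K_c(\kappa)\prod_i\big(L(\psi_i)X_i\big)_c .
\end{equation}
On $\cM_{g,2}$ we have $\pi^*\kappa_k=\kappa_k-\psi_2^k$ and $\pi^*\psi_1=\psi_1$, so (C4) forces~\eqref{eq:K}. Letting $d$ grow, we get a symplectic $L$ such that $\Omega$ and $\Omega^L$ agree on $\cM_{g,n}$, in any given degree, for large $g$. Formula~\eqref{eq:smooth} also shows that $L\mapsto\Omega^L$ is injective.

\emph{Step 2: stable curves.} We prove $\Omega_{g,n}=\Omega^L_{g,n}$ for $n\geq1$ by induction on $2g-2+n$. The case $n=0$ then follows from (C4), since $\pi^*$ is injective. Put $d=3g-3+n$, take $G$ large, and work in degrees at most $2d$.

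Call the component carrying the last marked point special. Let $\cN\subset\oM_{g+G,n}$ consist of the curves whose graph arises from a stable graph of type $(g,n)$ by adding $G$ to the genus of the special vertex. This set of graphs is closed under contraction of edges, so $\cN$ is open.

Divide $\cN$ into pieces according to the graph obtained by contracting all edges not adjacent to the special vertex. Each piece is a finite quotient of a product
\[
\cM_{h,m}\times\prod_i\oM_{g_i,n_i},\qquad h\geq G,\quad n_i\geq1,\quad 2g_i-2+n_i<2g-2+n,
\]
with $m$ bounded independently of $G$. The class $\Omega-\Omega^L$ vanishes on every piece, by (C2), (C3), Step 1 and the induction hypothesis.

The number $3h-3+m$ drops when the special component degenerates. If we add the pieces in decreasing order of this number, the unions are therefore open, and each new piece is closed in its union. The Euler class of its normal bundle is $\prod(-\psi-\tpsi)$, taken over the nodes of the special component. Each factor contains a $\psi$-class of $\cM_{h,m}$, which is a free variable in the degrees considered. So multiplication by the Euler class is injective in these degrees. The Gysin sequence now shows, one piece at a time, that $\Omega-\Omega^L$ vanishes on $\cN$.

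Finally, let $\mathcal D=\oM_{g,n}\times\cM_{G,2}$ be the locus obtained by attaching a smooth curve at the last point. Then $\cN\cup\mathcal D$ is open, and $\mathcal D$ is a smooth closed divisor in it. Hence the restriction of $\Omega-\Omega^L$ to $\mathcal D$ is a multiple of $\psi_n+\tpsi$, where $\tpsi$ belongs to the other branch of the node. By (C2), this restriction is $\Omega_{g,n}-\Omega^L_{g,n}$ composed with $Q_G$ in the last argument. Substitute $\tpsi=-\psi_n$ and set the other generators of $H^*(\cM_{G,2})$ to zero. Since $Q_G(0;-\psi_n,0)$ is invertible, we get $\Omega_{g,n}=\Omega^L_{g,n}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

By Propositions~\ref{prop:symplectic} and~\ref{prop:cohft}, $\Omega=\Omega^\Lc$ is a CohFT. Proposition~\ref{prop:flat} and Lemma~\ref{lem:forget} give~\eqref{eq:shift}. Replacing $\Delta$ and $\Lc(\psi)$ by $t\Delta$ and $\Lc(\psi/t)$ multiplies the part of~\eqref{eq:graph} in $H^{2k}$ by $t^{g-1-k}$. Since $\delta_EX=X-\nabla_XE$, equation~\eqref{eq:shift} for $Y=E$ is exactly~\eqref{eq:hom}. This proves existence.

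By Theorem~\ref{thm:class}, any homogeneous CohFT is of the form $\Omega^L$. Since $\cV$ is a matrix, \eqref{eq:hom} is an identity of tensors, and its last term is given by Lemma~\ref{lem:forget}. Restrict it to $\cM_{g,3}$ for large $g$, set $\kappa=0$ and $\psi_1=\psi_2=0$, and take the first two indices equal. The matrices $\cV$ and $[\cU,L_1]$ have zero diagonal, so they contribute nothing in the first two arguments. Using~\eqref{eq:smooth} and dividing by $\Delta^{g-1}$, we find
\[
\psi\,\partial_\psi L+\psi^{-1}[\cU,L]-L\cV=(g+\tfrac12)(1-2\rho)L,\qquad \rho=[L_1,\cU]e .
\]
To any given order in $\psi$ this holds for all large $g$, so both sides vanish. Proposition~\ref{prop:dubrovin} gives $L=\Lc$. \qed

\section{The tau function}
\label{sec:tau}

In this section we prove that the intersection numbers of the homogeneous theory $\Omega$ satisfy the 2D Toda hierarchy.

\subsection{The potential and the Toda times}

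For $q\in T[[\psi]]$, the total ancestor potential is
\begin{equation}\label{eq:Z}
Z(q)=\exp\sum_{\substack{g\geq0,\ n\geq1\\2g-2+n>0}}\frac{\epsilon^{2g-2+n}}{n!}\int_{\oM_{g,n}}\Omega_{g,n}\big(q(\psi_1),\dots,q(\psi_n)\big).
\end{equation}
Each power of $\epsilon$ involves finitely many terms. The Toda times are $\bt=(s,t,\bar t)$, where from now on $s\in\Z$ is the lattice variable, $t=(t_1,t_2,\dots)$ and $\bar t=(\bar t_1,\bar t_2,\dots)$. They enter through the constant terms $(\lambda^n)_0$ and $(\bla^n)_0$, which up to normalization are the Hamiltonian densities of the dispersionless hierarchy:
\[
\phi(\bt)=se+\sum_{n\geq1}\sum_{k\geq0}\psi^k\grad\partial_e^k\big(t_n(\lambda^n)_0-\bar t_n(\bla^n)_0\big).
\]

Use the local coordinates $k=\lambda(z)$ near $\infty$ and $k=1/\bla(z)$ near $0$, and write $[k]=(k,k^2/2,k^3/3,\dots)$. Put
\begin{align*}
a(z)&=(0,-[k^{-1}],0), & \chi_z(\bt)&=k^s\exp\textstyle\sum t_nk^n &&\text{near }\infty,\\
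a(z)&=(1,0,-[k]), & \chi_z(\bt)&=k^s\exp\textstyle\sum\bar t_nk^{-n} &&\text{near }0 .
\end{align*}
A \emph{tau function of the 2D Toda hierarchy}~\cite{UT} is a solution of the bilinear identity
\begin{equation}\label{eq:hirota}
\Big(\oint_\infty-\oint_0\Big)\,\chi_z(\bt-\bt')\,\tau(\bt+a(z))\,\tau(\bt'-a(z))\,dk=0\qquad\text{for all }\bt,\bt',
\end{equation}
where each integral extracts the coefficient of $dk/k$.

The unstable genus zero term is the symmetric bilinear form $\beta$ in the times given by the Grunsky coefficients of $(\lambda,\bla)$:
\begin{equation}\label{eq:beta}
\exp\beta\big(a(z),a(\tz)\big)=\begin{cases}(z-\tz)/(k-\tilde k)&\text{for $z,\tz$ both near $\infty$ or both near $0$},\\ (z-\tz)/k&\text{for $z$ near $\infty$ and $\tz$ near $0$}.\end{cases}
\end{equation}

\begin{theorem}\label{thm:toda}
At every point of $\Mss$ and for every $q\in T[[\psi]]$, the series
\[
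\tau(\bt)=e^{\beta(\bt,\bt)/2}\,Z\big(q+\phi(\bt)\big)
\]
in $\epsilon,t,\bar t$ is a tau function of the 2D Toda hierarchy.
\end{theorem}

In the variables $\epsilon\bt$ and $\epsilon q$, the logarithm of $\tau$ has the usual genus expansion $\sum_g\epsilon^{2g-2}F_g$.

\subsection{A generating series of insertions}

For $z$ near $\infty$ or near $0$, let $x$ be $-\lambda(z)$ or $\bla(z)$ respectively. Define $\Phi_0(z)\in T$ and $\Phi(z),W(z)\in T[[\psi]]$ by
\[
\Phi_0(z)_b=\frac b{z-b},\qquad \Phi(z)=\sum_{j\geq0}\Big(-\psi\frac d{dx}\Big)^j\Phi_0(z),\qquad W(z)_c=\left\langle\frac{d\tz}{z-\tz}\right\rangle_c ,
\]
where the formal integral is taken in $\tz$.

\begin{lemma}\label{lem:Phi}
We have $\phi(a(z))=-\Phi(z)$ and $\Lc\Phi(z)=W(z)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:loewner}, $\Phi_0$ is the gradient of $-\log z$ at fixed $x$. Lagrange inversion gives
\[
\log z=\log\lambda-\sum_{n\geq1}(\lambda^n)_0\frac{\lambda^{-n}}n\ \text{ near }\infty,\qquad \log z=u-\log\bla+\sum_{n\geq1}(\bla^n)_0\frac{\bla^{-n}}n\ \text{ near }0 .
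\]
Moreover $\grad u=e$, and on these series $-d/dx$ agrees with $\partial_e$ at fixed $x$. This proves the first formula. By~\eqref{eq:L}, \eqref{eq:loewner2} and~\eqref{eq:parts},
\[
(\Lc\Phi_0(z))_c=\left\langle\frac{d\tz}{z-\tz}\right\rangle_c+\frac1{x'(z)}\left\langle\frac{dx_c(\tz)}{\tz-z}\right\rangle_c=\Big(1+\psi\frac d{dx}\Big)W(z)_c ,
\]
which proves the second.
\end{proof}

\subsection{Finite sets of critical points}

For $f\in T[[\psi]]$, let $\widehat Z(f)$ be the series obtained from~\eqref{eq:Z} and~\eqref{eq:graph} by placing $f(\psi_i)_{c_i}$ on the legs. Thus $Z(q)=\widehat Z(\Lc q)$. We regard its coefficients as expressions in $\Delta^{\pm1}$ and in the coefficients of $K$, $B$ and $f$. Let $\widehat Z^I$ be the $I$-value.

By~\eqref{eq:LX} and Proposition~\ref{prop:symplectic}, the vertex factors are determined by $\langle d\log z\rangle_c$ and the edge factors are $\langle d\tilde dH\rangle_{c\tc}$. So $\widehat Z^I$ is the graph sum of the local spectral curve with germs $x_c$ for $c\in I$, with $y=\log z$, and with kernel $dz\,d\tz/(z-\tz)^2$. We use two known results about such curves.
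\begin{enumerate}[label=(\roman*)]
\item The stable differentials of topological recursion are given by this graph sum with $dW(z_i)$ on the legs, up to a constant rescaling of $y$ that depends on conventions (\cite{Eyn}, \cite[\S3]{DOSS}).
\item On the sphere with this kernel, the differentials are KP integrable for arbitrary germs $x,y$ at finitely many points where $dx$ has a simple zero and $dy\neq0$ (\cite[Theorem 4.1]{ABDKS}).
\end{enumerate}
Expand at $\infty$ in the coordinate $1/z$, and write $W(z)=\sum_{n\geq1}W_nz^{-n}/n$. Together, (i) and (ii) state that $\tau^I(t)=\widehat Z^I(\sum t_nW_n)$ satisfies
\begin{equation}\label{eq:KP}
\oint_\infty e^{\sum(t_n-t_n')z^n}\,\tau^I(t-[z^{-1}])\,\tau^I(t'+[z^{-1}])\,dz=0 .
\end{equation}

\begin{lemma}\label{lem:plucker}
Let $f\in T[[\psi]]$ and $m\geq0$, and let $z_1,\dots,z_l\in\C^*$ be distinct points, each near $0$ or $\infty$. Then the residues at $z_1,\dots,z_l,\infty$ of the form
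\begin{equation}\label{eq:plucker}
\frac{z^m\,dz}{\prod_i(z-z_i)}\ \widehat Z\Big(f+\sum_iW(z_i)-W(z)\Big)\,\widehat Z\big(f+mW(0)+W(z)\big)
\end{equation}
add up to zero.
\end{lemma}

\begin{proof}
At each order in $\epsilon$ the sum of the residues is an expression. By Lemma~\ref{lem:transfer} it suffices to prove the claim for $\widehat Z^I$.

In~\eqref{eq:KP} put $t=t^0+\sum_i[z_i^{-1}]$ and $t'=t^0+m[p^{-1}]$, with $z_i$ and $p$ large. The exponential becomes a constant multiple of $(z-p)^m/\prod_i(z-z_i)$, and the integral is taken over a circle separating $I$ from the $z_i$. This gives the claim for $f=\sum t_n^0W_n$, with $z^m$ and $W(0)$ replaced by $(z-p)^m$ and $W(p)$.

The coefficient of $\psi^j$ in $W(z)_c$ is a rational function that vanishes at $\infty$. Its only pole is $c$, of order exactly $2j+1$. These functions are linearly independent, so any finite number of the coefficients of $f|_I$ can be prescribed by a choice of $t^0$. Hence the identity holds for all $f$. At each order in $\epsilon$ it is rational in $z_i$ and $p$. It therefore holds for all values outside $I$, in particular for $p=0$.
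\end{proof}

\subsection{Proof of Theorem~\ref{thm:toda}}

Fix $s$ and $s'$, and divide~\eqref{eq:hirota} by $e^{(\beta(\bt,\bt)+\beta(\bt',\bt'))/2}$. By~\eqref{eq:beta} we have $\exp\beta(a(z),a(z))=dz/dk$. Using Lemma~\ref{lem:Phi}, the integrand becomes
\begin{equation}\label{eq:integrand}
\chi_z(\bt-\bt')\,e^{\beta(\bt-\bt',a(z))}\,Z\big(q+\phi(\bt)-\Phi(z)\big)\,Z\big(q+\phi(\bt')+\Phi(z)\big)\,dz .
\end{equation}
Any finite number of power sums are algebraically independent when there are enough variables. It is therefore sufficient to check~\eqref{eq:hirota} for
\[
\bt-\bt'=m\,a(0)-\sum_ia(z_i),
\]
with arbitrarily many points $z_i$ near $\infty$ and near $0$. Here $m$ is $s-s'$ plus the number of points near $0$, so we may assume $m\geq0$.

By~\eqref{eq:beta}, the function $\chi_z(a(\tz))\,e^{\beta(a(\tz),a(z))}$ equals $(\tz-z)/\tilde k$ for $\tz$ near $\infty$, and $z-\tz$ for $\tz$ near $0$. This holds both for $z$ near $\infty$ and for $z$ near $0$. By Lemma~\ref{lem:Phi}, the form~\eqref{eq:integrand} is thus, at both punctures, the same constant multiple of~\eqref{eq:plucker} with $f=\Lc(q+\phi(\bt'))-mW(0)$.

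The two integrals in~\eqref{eq:hirota} are now taken over a large and a small circle, and the $z_i$ lie outside the annulus that they bound. The first is minus the sum of the residues at $\infty$ and at the $z_i$ near $\infty$. The second is the sum of the residues at the $z_i$ near $0$. Their difference vanishes by Lemma~\ref{lem:plucker}. \qed

\appendix

\section{The genus one potential}

As an example, we compute the primary potential in genus one, also called the $G$-function. It equals $-u/24$, as for the quantum cohomology of $\mathbb P^1$.

\begin{proposition}
On $\Mss$ we have $\int_{\oM_{1,1}}\Omega_{1,1}(X)=-X_u/24$.
\end{proposition}

\begin{proof}
The two graphs in~\eqref{eq:graph} give
\[
\sum_c\left(\frac{(\Lc_1X)_c-X_c(\Lc_1e)_c}{24}+\frac{X_cB_{cc}(0,0)}{2\Delta_c}\right).
\]
Here $B_{cc}(0,0)/\Delta_c$ is one sixth of the Schwarzian derivative of $z$ with respect to $\xi$. Put $x=x_c$ and $f=\partial_Xx_c$, and let numerical subscripts denote derivatives in $\log z$. With $V=f/x_1$, the summand is
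\[
\frac1{48}\left(\frac{f_2-2f}{x_2}-\frac{f_1x_3+fx_4}{x_2^2}+\frac{fx_3^2}{x_2^3}\right)\bigg|_{z=c}=\frac1{24}\res_{c}\Big(\frac{V_1x_2}{x_1}-V\Big)\frac{dz}z .
\]
Let $\omega_s$ be the form under the residue for $x=\lambda_s$, $s\in\C$. On $\A$ it is a holomorphic form independent of $s$, plus a sum of terms $h\,d\sigma/(\sigma-s)^j$ with $h$ holomorphic and independent of $s$. Integration by parts gives
\[
\oint_{c\in S^1}\big(\res_c\omega_{\sigma(c)}\big)(\theta_0-\theta_1)=\oint_{S^1}(\omega_0-\omega_1).
\]
After adding the points of $C_0$, the residue theorem leaves $-\frac1{24}(\res_\infty\omega_0+\res_0\omega_1)$. We have $V=O(1/z)$ at $\infty$ and $V=-X_u+O(z)$ at $0$. So the two residues are $0$ and $X_u$.
\end{proof}

\end{document}
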